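\documentclass[a4paper,11pt]{amsart}

\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\WW}{\mathbb W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
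\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}

\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Congruence ball quotients and free groups]{Congruence ball quotients, irrational pencils and free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Holomorphic one-forms on a congruence quotient of simplest type of the complex $n$-ball are known to be theta series. We attach Fourier coefficients to them, even when the quotient has no cusps, and prove a product formula for these coefficients. It follows that for $n\geq 12$ no such quotient maps onto a curve of genus at least two, and that no congruence lattice of simplest type in $\SU(n,1)$ has a non-abelian free quotient. For $n\geq 4$ we bound the genus and the rank in terms of the degree of the ground field. Non-congruence subgroups are not covered.
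\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide whether congruence lattices of simplest type in $\SU(n,1)$ can map onto a non-abelian free group when $n$ is large. In geometric terms, we ask whether the corresponding ball quotients can carry an \emph{irrational pencil}, by which we mean a morphism onto a curve of genus at least two.

For real hyperbolic lattices of simplest type, free quotients exist in all dimensions. Millson \cite{Mil} obtained non-zero first Betti numbers from totally geodesic hypersurfaces, and Lubotzky \cite{Lub} used the same hypersurfaces to show that these lattices are \emph{large}: a subgroup of finite index maps onto a non-abelian free group. Complex hyperbolic space of dimension $n\geq2$ has no totally geodesic real hypersurfaces. Nevertheless, ball quotients with irrational pencils exist for $n=2$ by Livn\'e \cite{Liv} and for $n=3$ by Deraux \cite{Der}. In the opposite direction, Koziarz and Mok \cite{KoM} proved that a pencil on a compact ball quotient of dimension $n\geq 2$ is never a submersion.

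By the theorem of Castelnuovo--de Franchis, an irrational pencil amounts to two linearly independent holomorphic one-forms whose wedge product is zero. One-forms on congruence quotients of simplest type were constructed from theta series by Kazhdan \cite{Kaz} and Shimura \cite{Shi}, and every one-form on such a quotient arises in this way \cite{GR,BMM,Liu}. The closest results on their products are those of Clozel \cite{Clo} and Venkataramana \cite{Ven}, which show that a product becomes non-zero after one factor is replaced by a suitable Hecke translate. To exclude pencils one has to treat two given forms of arbitrary level, with no translate allowed.

We prove the following statement (see Theorem \ref{thm:main}):
\begin{equation}\label{main}
\text{if $n\geq 12$, then $X_\Gamma$ has no irrational pencil.}
\end{equation}
The objects in \eqref{main} are described in Section \ref{sec:notation}. Briefly, $E$ is any CM field, $F$ is its maximal totally real subfield, and $d=[F:\Q]$. The space $V$ is Hermitian over $E$, of signature $(n,1)$ at one real place of $F$ and definite at the others; the arithmetic subgroups of $\SU(V)$ are the lattices \emph{of simplest type}. The group $\Gamma$ is any neat congruence subgroup of $\SU(V)$, and $X_\Gamma$ is the quotient of the ball by $\Gamma$, smoothly compactified if $F=\Q$. The constant $12$ depends neither on $E$ nor on the level. In lower dimensions we obtain a bound:
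\begin{equation}\label{main2}
\text{if $n\geq 4$ and $X_\Gamma$ maps onto a curve of genus $g$, then $g\leq 2^{d-1}$.}
\end{equation}

We record two consequences, both valid if $n\geq 12$, or if $n\geq 4$ and $F=\Q$ (see \S\ref{sec:appl}). The first concerns the cup product (Corollary \ref{cor:cup}):
\begin{equation}\label{intro1}
u\cup v\neq 0\quad\text{for all linearly independent }u,v\in H^1(X_\Gamma,\C).
\end{equation}
The second answers the question we started from (Corollary \ref{cor:free}):
\begin{equation}\label{intro2}
\text{no congruence subgroup of $\SU(V)$ maps onto a non-abelian free group.}
\end{equation}
To our knowledge, \eqref{intro1} and \eqref{intro2} were not known for the congruence tower of any cocompact lattice of simplest type.

The proof uses a substitute for $q$-expansions. The space $V$ contains no totally isotropic plane, but for $n\geq 4$ it contains one at every finite place. Following the theory of rank of Howe \cite{How} and Li \cite{Li89}, we use these planes to attach to a theta series a family of coefficients, indexed by Hermitian $2\times2$ matrices of rank one. The Siegel--Weil formula, in the form used by Li \cite{Li92}, turns a relation between wedge products into a convolution identity between coefficients. We evaluate this identity at a matrix whose determinant has the smallest possible norm. Minimality forces the surviving terms to correspond to well separated points of a polydisc, with a separation that does not depend on the level. One term then dominates the others, as in the theory of interpolation in Bergman spaces \cite{Roc}.

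Our results fall short of deciding whether these lattices are large. They show that for $n\geq12$ a subgroup of finite index with a non-abelian free quotient must be a non-congruence subgroup, and no description of one-forms by theta series is available for such subgroups. In particular, we do not exclude maps from $X_\Gamma$ to a curve of genus at most one having multiple fibres. We also do not know the best constant in \eqref{main}.

\section{Notation and assumptions}\label{sec:notation}

Let $F$ be a totally real field with real places $\tau_1,\dots,\tau_d$, and let $E/F$ be a totally imaginary quadratic extension. We write $\Nm$ for the norm from $F$ to $\Q$, and $\A$, $\A_f$ for the adeles and the finite adeles of $F$. For an $F$-vector space $M$ we put $\widehat M=M\otimes_F\A_f$. Hermitian spaces are non-degenerate and defined over $E$, and $W^-$ denotes $W$ with the opposite form. We write $\Isom(W,W')$ for the set of isometries from $W$ onto $W'$ defined over $E$.

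\subsection{Ball quotients}
We fix a Hermitian space $V$ of dimension $m=n+1$.

\begin{assumption}
Throughout the paper:
\begin{itemize}
\item $V$ has signature $(n,1)$ at $\tau_1$ and is positive definite at $\tau_2,\dots,\tau_d$;
\item $n\geq 4$, so that $m\geq 5$.
\end{itemize}
\end{assumption}

Let $G=\SU(V)$ and $[G]=G(F)\backslash G(\A)$, with its invariant probability measure. The symmetric space of $G$ is the complex $n$-ball $\B$, and $\Omega$ denotes its invariant K\"ahler form. For a neat congruence subgroup $\Gamma\subseteq G(F)$ put $S_\Gamma=\Gamma\backslash\B$. If $d>1$, then $S_\Gamma$ is projective and we set $X_\Gamma=S_\Gamma$. If $d=1$, we let $X_\Gamma$ be the smooth toroidal compactification of $S_\Gamma$. By strong approximation, mean values over the manifolds $S_\Gamma$ are integrals over $[G]$.

\subsection{Hermitian matrices of rank one}
A Hermitian line $L$ has a \emph{sign} $s(L)\in\{\pm1\}^d$, which records its signature at the real places. For a Hermitian space $W$ and $y\in W^2$, let $T(y)\in\Herm_2(E)$ be the Gram matrix of $y$.

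Let $\Xi\subseteq\Herm_2(E)$ be the set of matrices of rank one. Each $\xi\in\Xi$ equals $T(x_\xi)$ for some line $L_\xi$ and some $x_\xi\in L_\xi^2$. The pair $(L_\xi,x_\xi)$ is unique up to a unique isometry, and we set $s(\xi)=s(L_\xi)$. Consider the symmetric $F$-bilinear form $[A,B]=\tr(A\adj B)$ on $\Herm_2(E)$. For $\xi,\xi'\in\Xi$ we have $[\xi,\xi']=\det(\xi+\xi')$, which vanishes exactly when $\xi$ and $\xi'$ are proportional.

\subsection{Frames}\label{sec:frames}
Let $T\in\Herm_2(E)$ be non-singular. A \emph{frame} of $T$ is an ordered pair $P=(\xi_1,\xi_2)\in\Xi^2$ with $\xi_1+\xi_2=T$. Put
\[W_P=L_{\xi_1}\oplus L_{\xi_2},\qquad x_P=x_{\xi_1}+x_{\xi_2}\in W_P^2.\]
Then $x_P$ is a basis of $W_P$ with Gram matrix $T$. For two frames $P,P'$ of $T$ there is a unique isometry $\gamma_{P,P'}\colon W_P\to W_{P'}$ taking $x_P$ to $x_{P'}$. In this way the frames of $T$ are the ordered decompositions of a single Hermitian plane into two orthogonal lines.

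Let $I$ be the set of real places at which this plane is indefinite. For $\tau\in I$, the positive lines at $\tau$ form a copy of the unit disc $\D$. Exactly one of the two lines of $P$ is positive at $\tau$, and it gives a point $z_{P,\tau}\in\D$. Define
\[h(z,w)=\frac{|1-z\bar w|^2}{(1-|z|^2)(1-|w|^2)},\qquad H(P,P')=\prod_{\tau\in I}h(z_{P,\tau},z_{P',\tau}).\]
Recall that $h=\cosh^2\rho$ for an invariant distance $\rho$ on $\D$. We use the notation $H$ for any two orthogonal decompositions of the same plane.

\begin{lemma}\label{lem:frames}
Let $P=(\xi_1,\xi_2)$ and $P'=(\xi_1',\xi_2')$ be frames of $T$. There is $t\in F$ with the following properties.
\begin{enumerate}
\item $[\xi_1,\xi_2']=[\xi_2,\xi_1']=t\det T$ and $[\xi_1,\xi_1']=[\xi_2,\xi_2']=(1-t)\det T$.
\item If $\{\xi_1,\xi_2\}\neq\{\xi_1',\xi_2'\}$, then $t\neq0,1$.
\item If $\tau\notin I$, then $0\leq\tau(t)\leq1$. If $\tau\in I$, then $|\tau(t(1-t))|=h_\tau(h_\tau-1)$, where $h_\tau=h(z_{P,\tau},z_{P',\tau})$.
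\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=[\xi_1,\xi_2']/\det T$. Part (1) follows from $[\xi_i,T]=[\xi'_i,T]=\det T$. If $t=1$, then $\xi_i'$ is proportional to $\xi_i$ for $i=1,2$. Since $\xi_1,\xi_2$ are linearly independent, this gives $P'=P$. The case $t=0$ is symmetric, so (2) holds.

Let $p_i,p_i'$ be the orthogonal projections onto the lines of $P,P'$, and let $e,e'$ span the images of $p_1,p_1'$. Then
\[t=\det(p_1+p_2')=\tr(p_1p_1')=\frac{(e,e')(e',e)}{(e,e)(e',e')}.\]
At a definite place this lies in $[0,1]$. At an indefinite place it equals $h_\tau$ or $1-h_\tau$, according as $e$ and $e'$ have equal or opposite signs. This proves (3).
\end{proof}

\section{Theta series}

In this section we recall how one-forms are obtained from the Weil representation, and we compute the pairing between two products of such forms.

\subsection{Weil representations}
Fix $\delta\in E^\times$ with $\bar\delta=-\delta$, and let $\psi$ be the standard character of $\A/F$. For a Hermitian space $W$, give $V\otimes_EW$ the symplectic form $\Tr_{E/F}\bigl(\delta(\,,)_V(\,,)_W\bigr)$. Let $\omega_W$ be the Schr\"odinger representation of its adelic Heisenberg group with central character $\psi$, on Schwartz--Bruhat functions. It has an inner product $\langle\,,\rangle$ and a theta distribution $\Theta_W$. The metaplectic cover splits uniquely over $G(\A)$. Thus $G(\A)$ acts on $\omega_W$, and $\Theta_W$ is invariant under $G(F)$. We write
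\[\omega_W=\omega_{W,\infty}\otimes\cS_W\]
for the factorization into archimedean and finite parts. There are identifications $\omega_{W\oplus W'}=\omega_W\,\widehat\otimes\,\omega_{W'}$ and $\omega_{W^-}=\overline{\omega_W}$, compatible with all these structures.

For $\gamma\in\Isom(W,W')$, there is a unique operator $\omega(\gamma)\colon\omega_W\to\omega_{W'}$ which intertwines the Heisenberg groups along $1\otimes\gamma$ and respects the theta distributions. It is unitary and commutes with $G(\A)$. It is a product $\omega_\infty(\gamma)\otimes\omega_f(\gamma)$ of unitary operators, determined up to a pair of mutually inverse scalars.

\subsection{One-forms}
Let $L$ be a Hermitian line, and fix a base point of $\B$. The Fock model of $\omega_L$ at $\tau_1$ is a polynomial ring $\C[z_1,\dots,z_n,w]$. Let $e_1,\dots,e_n$ be the corresponding orthonormal basis of covectors at the base point. After changing the sign of $\delta$ if necessary, these have type $(1,0)$ when $L$ is positive at $\tau_1$, and type $(0,1)$ otherwise. Let $\phi_L$ be the tensor product of $n^{-1/2}\sum_iz_i\otimes e_i$ with the vacuum vectors at $\tau_2,\dots,\tau_d$; see \cite[Chapter VIII]{BW}. We make these choices so that $\phi_{L^-}=\overline{\phi_L}$.

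For $\varphi\in\cS_L$, the function
\[g\longmapsto\Theta_L\bigl(\omega_L(g)(\phi_L\otimes\varphi)\bigr)\]
on $G(F\otimes\R)$ defines a closed one-form $\theta(\varphi)$ on $\B$, invariant under a congruence subgroup. It is holomorphic if $L$ is positive at $\tau_1$, and $\theta(\bar\varphi)=\overline{\theta(\varphi)}$. For $u\in\Isom(L,L')$ we normalize $\omega_\infty(u)$ by $\omega_\infty(u)\phi_L=\phi_{L'}$, and we write $u_*$ for the resulting operator $\omega_f(u)$. Then $\theta(u_*\varphi)=\theta(\varphi)$ and $(uu')_*=u_*u'_*$.

A \emph{theta datum of sign $s$} is a finite formal sum $\varphi=\sum\varphi_L$, with $\varphi_L\in\cS_L$ and $s(L)=s$. We extend $\theta$ by linearity, and denote by $\cA_s$ the space of forms $\theta(\varphi)$ with $\varphi$ of sign $s$.

\subsection{Hodge substructures}
Let $\mathbf H$ be the direct limit, over all levels, of the first complex cohomology groups of the Shimura varieties of $\Un(V)$, smoothly compactified if $d=1$. We use the following description, valid for $m\geq3$. It is \cite[Proposition 4.13]{Liu}, together with its proof and the local results of \cite[Appendix D]{Liu}; see also \cite{GR,BMM}.

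\begin{theorem}[Liu]\label{thm:Liu}
There is a decomposition $\mathbf H=\bigoplus_\mu\mathbf H_\mu$ of $\Un(V)(\A_f)$-modules. Here $\mu$ runs over the conjugate symplectic Hecke characters of $E$ such that $\mu|\cdot|_E^{-1/2}$ is algebraic with infinity type a CM type $\Phi_\mu$. The following properties hold.
\begin{enumerate}
\item $\mathbf H_\mu$ is spanned by theta series attached to lines of a single sign $s(\mu)$. The $\tau$-component of $s(\mu)$ records which of the two embeddings above $\tau$ lies in $\Phi_\mu$. The restrictions of these series to $\B$ lie in $\cA_{s(\mu)}$.
\item At a place of $F$ split in $E$, every irreducible constituent of $\mathbf H_\mu$ is unitarily induced from a unitary character $(\mu_w\circ\det)\boxtimes\nu$ of $\GL_{m-1}\times\GL_1$, where $w$ is the place of $E$ used to identify the unitary group with $\GL_m$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:pure}
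Let $U\subseteq H^1(X_\Gamma,\Q)$ be a Hodge substructure. Then $U^{1,0}$ is the sum of the spaces $U^{1,0}\cap\cA_s$, where $s$ runs over the $2^{d-1}$ signs which are positive at $\tau_1$.
\end{lemma}

\begin{proof}
Let $\sigma\in\Aut(\C)$ act on $\mathbf H$ through the coefficients. At an unramified split place of norm $q$, the rationally normalized Satake parameters of a constituent of $\mathbf H_\mu$ are the numbers $\mu_w(\varpi)q^{1/2+j}$ for $0\leq j\leq m-2$, together with one number of absolute value $q^{(m-1)/2}$. The automorphism $\sigma$ preserves geometric progressions of ratio $q$. Hence it carries $\mathbf H_\mu$ to $\mathbf H_{\mu'}$, where $\mu'|\cdot|_E^{-1/2}$ is the $\sigma$-conjugate of $\mu|\cdot|_E^{-1/2}$. In particular $\Phi_{\mu'}=\sigma\Phi_\mu$.

Let $e$ be the Hodge projector onto classes of type $(1,0)$. It projects $\mathbf H$ onto the sum of the $\mathbf H_\mu$ with $\iota_1\in\Phi_\mu$, for a fixed embedding $\iota_1$ above $\tau_1$. Therefore $\sigma^{-1}e\sigma$ projects onto the sum of the $\mathbf H_\mu$ with $\sigma^{-1}\iota_1\in\Phi_\mu$. As $\Aut(\C)$ acts transitively on the embeddings of $E$, the projector onto $\bigoplus_{s(\mu)=s}\mathbf H_\mu$ is a product of such conjugates of $e$. These operators are defined on every rational Hodge structure of weight one and commute with all morphisms. So they commute with restriction to the neutral component, and they preserve $U\otimes\C$. The lemma now follows from Theorem \ref{thm:Liu}(1).
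\end{proof}

\subsection{The Siegel--Weil formula}
Let $\WW$ be a split Hermitian space of dimension $2k$. A maximal totally isotropic subspace $Y\subseteq\WW$ gives a model of $\omega_{\WW}$ on the Schwartz--Bruhat space of $V(\A)^k$, in which $G(\A)$ acts linearly and $\Theta_\WW$ is summation over $V^k$. Let $\lambda_Y$ be evaluation at $0$ in this model. It is invariant under $G(\A)$ and is a product of local functionals.

\begin{lemma}\label{lem:SW}
If $k\leq2$, then for all $\Psi\in\omega_\WW$ we have
\[\int_{[G]}\Theta_\WW\bigl(\omega_\WW(g)\Psi\bigr)\,dg=\sum_Y\lambda_Y(\Psi),\]
and both sides converge absolutely.
\end{lemma}

\begin{proof}
Since $m>2k$, this formula with $\Un(V)$ in place of $G$ is \cite[Th\'eor\`eme 5]{Weil}. By Fourier inversion on the compact quotient $\Un(1)(F)\backslash\Un(1)(\A)$, it is enough to show that the integral over $\Un(V)(F)\backslash\Un(V)(\A)$ vanishes when twisted by $\chi\circ\det$, for any non-trivial character $\chi$ of this quotient.

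By weak approximation, $\chi_v\neq1$ for some finite place $v$. As $m>2k$, the stabilizer of any point of $V_v^k$ contains the unitary group of a non-degenerate line. On this group the unitary character $\chi_v\circ\det$ is non-trivial, so it is not a modulus character. Thus no orbit carries a non-zero $\chi_v\circ\det$-equivariant distribution. By \cite[\S6]{BZ}, neither does $V_v^k$.
\end{proof}

Suppose that $\WW=W\oplus W'^{-}$ and that $Y$ is the graph of $\gamma\in\Isom(W,W')$. The usual doubling identity (see \cite{Li92}) then reads
\begin{equation}\label{eq:graph}
\lambda_Y(\Psi\otimes\overline{\Psi'})=\langle\omega(\gamma)\Psi,\Psi'\rangle.
\end{equation}
If $W=W'=L$ is a line, then every $Y$ is a graph. So for $\varphi\in\cS_L$ the mean square of $\theta(\varphi)$ is
\begin{equation}\label{eq:norm}
\|\theta(\varphi)\|^2=\sum_{u\in\Isom(L,L)}\langle u_*\varphi,\varphi\rangle.
\end{equation}

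\subsection{Products of two one-forms}
Let $\mathbf L=(L_1,L_2)$ be a pair of lines and $W=L_1\oplus L_2$. Define a map $\theta_{\mathbf L}$ on $\cS_W=\cS_{L_1}\otimes\cS_{L_2}$ by
\[\theta_{\mathbf L}(\varphi_1\otimes\varphi_2)=\theta(\varphi_1)\wedge\theta(\varphi_2).\]
It is the theta series with archimedean vector $\phi_{\mathbf L}=\phi_{L_1}\wedge\phi_{L_2}$, and it is square-integrable by Lemma \ref{lem:SW}. For square-integrable two-forms on some $S_\Gamma$ put
\[(\eta,\eta')=\frac1{\vol(S_\Gamma)}\int_{S_\Gamma}\eta\wedge\overline{\eta'}\wedge\Omega^{n-2}.\]
This pairing is independent of $\Gamma$ and invariant under $G(\A_f)$.

Let $\mathbf M=(M_1,M_2)$ be a second pair, let $W'=M_1\oplus M_2$, and let $\gamma\in\Isom(W,W')$. Apply the inner product of $\omega_{W',\infty}$ to the coefficients of
\[\omega_\infty(\gamma)\phi_{\mathbf L}\wedge\overline{\phi_{\mathbf M}}\wedge\Omega^{n-2},\]
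and divide by the volume form. Call the resulting number $\kappa(\gamma)$.

\begin{lemma}\label{lem:arch}
There is a constant $c_n>0$, depending only on $n$, such that
\[|\kappa(\gamma)|=c_n\,H(\gamma\mathbf L,\mathbf M)^{-m/2}.\]
\end{lemma}

\begin{proof}
We first compute the matrix coefficient between the vacuum vectors at a real place $\tau$. If $W$ is definite at $\tau$, its absolute value is $1$. If $W$ is indefinite at $\tau$ and $V$ is replaced by a line, its absolute value is the standard overlap $1/\cosh\rho=h^{-1/2}$ of the Gaussians attached to the two points of $\D$. Since $V$ is a sum of $m$ lines, we get $h^{-m/2}$. This settles the places $\tau\neq\tau_1$.

At $\tau_1$, two of the four lines $L_1,L_2,M_1^-,M_2^-$ of $\WW=W\oplus W'^-$ are positive and two are negative. Let $z_{i1},z_{i2}$ and $z'_{i1},z'_{i2}$ be their respective Fock variables. By \eqref{eq:graph}, the local factor of $\kappa(\gamma)$ is $\lambda_Y(\phi)$ up to sign and a non-zero constant depending on $n$. Here $Y$ is the graph of $\gamma$, and
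\[\phi=\sum_{i<j}(z_{i1}z_{j2}-z_{j1}z_{i2})(z'_{i1}z'_{j2}-z'_{j1}z'_{i2})\]
is a contraction of the form of Kudla--Millson \cite{KuM}.

Both $\phi$ and the vacuum vector $1$ are eigenvectors for the maximal compact subgroup $\Un(2)\times\Un(2)$ of the unitary group of $\WW$ at $\tau_1$. This subgroup acts transitively on the maximal totally isotropic subspaces $Y$ at $\tau_1$. Hence $|\lambda_Y(\phi)/\lambda_Y(1)|$ does not depend on $Y$. To see that it is not zero, take for $Y$ the graph of a map identifying the two positive lines with the two negative ones. Then $\lambda_Y(\phi)$ is the sum of the squared norms of the minors $z_{i1}z_{j2}-z_{j1}z_{i2}$.
\end{proof}

We set
\[R(\gamma)=c_n^{-1}\kappa(\gamma)\,\omega_f(\gamma)\colon\cS_W\longrightarrow\cS_{W'}.\]
This operator does not depend on the factorization of $\omega(\gamma)$. If $u_1,u_2$ are isometries of lines with targets $L_1,L_2$, and $\varsigma\colon L_2\oplus L_1\to L_1\oplus L_2$ exchanges the summands, then
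\begin{equation}\label{eq:R}
R\bigl(\gamma\circ(u_1\oplus u_2)\bigr)=R(\gamma)\circ(u_{1*}\otimes u_{2*}),\qquad
R(\gamma\circ\varsigma)(\varphi_2\otimes\varphi_1)=-R(\gamma)(\varphi_1\otimes\varphi_2).
\end{equation}
The first identity follows from the normalization of $u_{i*}$. The second holds because $\omega(\varsigma)$ exchanges the tensor factors, while the wedge product of covectors is antisymmetric.

\begin{proposition}\label{prop:pairing}
Suppose that $W$ and $W'$ are isometric, and let $\Phi\in\cS_W$, $\Phi'\in\cS_{W'}$. The series $\sum_\gamma\langle R(\gamma)\Phi,\Phi'\rangle$ over $\gamma\in\Isom(W,W')$ converges absolutely. If every $G(\A_f)$-invariant functional on $\cS_{W'}$ vanishes at $\Phi'$, then
\[\bigl(\theta_{\mathbf L}(\Phi),\theta_{\mathbf M}(\Phi')\bigr)=c_n\sum_{\gamma\in\Isom(W,W')}\langle R(\gamma)\Phi,\Phi'\rangle.\]
\end{proposition}

\begin{proof}
The left-hand side is a theta integral for the split space $\WW=W\oplus W'^-$, so Lemma \ref{lem:SW} applies. By \eqref{eq:graph}, the subspaces $Y$ which are graphs contribute the right-hand side. Any other $Y$ meets $W$ in an isotropic line $\ell$. It is then contained in $\ell^\perp=\ell\oplus W'^-$, so $Y=\ell\oplus\ell'$ for an isotropic line $\ell'\subseteq W'^-$. In this case $\lambda_Y=\lambda_\ell\otimes\lambda_{\ell'}$. Since $\lambda_{\ell'}$ is $G(\A_f)$-invariant, this term vanishes.
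\end{proof}

\section{Fourier coefficients on ball quotients}

We now define the coefficients of a theta series. We then prove that they determine the series, and that wedge products correspond to convolutions.

\subsection{The mixed model}\label{sec:mixed}
An anisotropic Hermitian space over a non-archimedean local field has dimension at most two. As $m\geq5$, at each finite place $v$ we can write $V_v$ as the orthogonal sum of two hyperbolic planes and a space $V_{0,v}$. At almost all $v$ we choose this decomposition compatibly with a fixed $\mathcal O_E$-lattice in $V$. We obtain the \emph{mixed model} (see \cite[Chapitre 2]{MVW} and \cite{Li89})
\[\cS_W=C_c^\infty(\widehat W^2,\cH_W),\qquad\langle\Phi,\Phi'\rangle=\int_{\widehat W^2}\langle\Phi(y),\Phi'(y)\rangle\,dy.\]
Here the inner product space $\cH_W$ is the restricted tensor product of the smooth Schr\"odinger representations attached to the spaces $V_{0,v}\otimes W$. The model is compatible with orthogonal sums and complex conjugation, and it has the following properties.
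\begin{itemize}
\item[(M1)] For $\gamma\in\Isom(W,W')$ there is a unitary map $\omega_0(\gamma)\colon\cH_W\to\cH_{W'}$ such that $(\omega_f(\gamma)\Phi)(y)=\omega_0(\gamma)\Phi(\gamma^{-1}y)$. The same holds for local isometries.
\item[(M2)] The group $G(F_v)$ has a unipotent subgroup $\Herm_2(E_v)$, whose element $b$ acts through multiplication by $\psi_v(\tr(bT(y_v)))$.
\item[(M3)] At almost all $v$, the standard unit vector $\Phi_{W,v}^\circ$ is the characteristic function of $\cL_v^2$ times a unit vector, where $\cL$ is any fixed lattice in $W$. A local isometry which matches the self-dual lattices also matches the standard vectors, up to a scalar of absolute value one.
\end{itemize}

\subsection{Coefficients}
We abbreviate $\cH_{L_\xi}$ to $\cH_\xi$.

\begin{definition}
For $\varphi\in\cS_L$ and $\xi\in\Xi$, the \emph{$\xi$-th coefficient} of $\varphi$ is
\[a_\varphi(\xi)=\sum_{u\in\Isom(L,L_\xi)}(u_*\varphi)(x_\xi)\in\cH_\xi.\]
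We extend this definition to theta data by linearity.
\end{definition}

The sum is finite. Indeed $L$ is definite at each real place, so a lattice in $L^2$ has only finitely many points with a given Gram matrix. If $\varphi$ has sign $s$, then $\supp a_\varphi$ consists of matrices of sign $s$ and is contained in a lattice of $\Herm_2(E)$. Moreover $\supp a_{\bar\varphi}=-\supp a_\varphi$.

\begin{lemma}[Expansion principle]\label{lem:expansion}
If $\theta(\varphi)\neq0$, then $\supp a_\varphi$ contains two matrices which are not proportional.
\end{lemma}

\begin{proof}
Using the operators $u_*$, we may assume that the lines occurring in $\varphi$ are pairwise non-isometric. Their coefficients then have disjoint supports, so we may assume that $\varphi\in\cS_L$ for a single line $L$.

An isometry $u$ of $L$ is an element of $E$ with $u\bar u=1$. Its denominator ideal $\mathfrak d$ determines it up to a root of unity, and the volume of $\supp\varphi\cap u\supp\varphi$ is $O\bigl([\mathcal O_E:\mathfrak d]^{-2}\bigr)$. These volumes have a finite sum. We may therefore exchange sum and integral in \eqref{eq:norm}, and we conclude that
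\[A(y)=\sum_u(u_*\varphi)(y)\]
is non-zero on a subset of $\widehat L^2$ of positive measure.

By the Borel--Cantelli lemma, almost every $y$ is non-zero at all finite places of $E$ and primitive at all but finitely many. These $y$ form a single orbit under $\SL_2(\widehat E)$, and this orbit contains $L^2\smallsetminus\{0\}$. The function $\varphi$ is invariant under a compact open subgroup $K\subseteq\SL_2(\widehat E)$, and by (M1) so is $A$. Strong approximation for $\SL_2$ now gives $x\in L^2\smallsetminus\{0\}$ with $A(x)\neq0$. Choose $g\in\SL_2(E)\cap K$ such that $xg\notin Ex$. Then $T(x)$ and $T(xg)$ lie in $\supp a_\varphi$ and are not proportional.
\end{proof}

\subsection{The product formula}
Fix a non-singular $T\in\Herm_2(E)$ and a frame $P_0$ of $T$. For each frame $P=(\xi_1,\xi_2)$ of $T$, property (M1) gives a linear map
\[J_P\colon\cH_{\xi_1}\otimes\cH_{\xi_2}\longrightarrow\cH_{W_{P_0}}
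\quad\text{such that}\quad\bigl(R(\gamma_{P,P_0})\Phi\bigr)(x_{P_0})=J_P\bigl(\Phi(x_P)\bigr).\]
Lemma \ref{lem:arch} and \eqref{eq:R} show that
\begin{equation}\label{eq:J}
\|J_P(c)\|=H(P,P_0)^{-m/2}\|c\|,\qquad J_{(\xi_2,\xi_1)}(c_2\otimes c_1)=-J_{(\xi_1,\xi_2)}(c_1\otimes c_2).
\end{equation}
The vector $s(\xi_1)+s(\xi_2)\in\Z^d$ records the signatures of $T$. It does not depend on $P$, and we denote it by $s(T)$.

\begin{proposition}\label{prop:product}
Let $\varphi_j,\varphi_j'$ be finitely many theta data, of signs $s_j,s_j'$, with $s_j+s_j'=s(T)$ for all $j$. Put
\[\eta=\sum_j\theta(\varphi_j)\wedge\theta(\varphi_j'),\qquad c_P=\sum_ja_{\varphi_j}(\xi_1)\otimes a_{\varphi'_j}(\xi_2)\]
for each frame $P=(\xi_1,\xi_2)$ of $T$.
\begin{enumerate}
\item The norms $\|c_P\|$ are bounded.
\item Suppose that $\eta=0$, or that $d>1$ and $\eta$ is exact on some $S_\Gamma$. Then
\[\sum_P\langle J_P(c_P),c\rangle=0\qquad\text{for all }c\in\cH_{W_{P_0}},\]
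and the series converges absolutely.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $W'=W_{P_0}$ and $x=x_{P_0}$. Let $\mathbf M$ be the pair of lines of $P_0$, and let $\cL'$ be the $\mathcal O_E$-lattice with basis $x$. The form $\eta$ is a finite sum of terms $\theta_{\mathbf L}(\Phi)$. For each of them, the plane $W=L_1\oplus L_2$ has the same signatures as $W'$. In each such $W$ we fix a lattice $\cL$ whose completion contains both entries of every point of $\supp\Phi$.

Every $\gamma\in\Isom(W,W')$ can be written uniquely as
\begin{equation}\label{eq:factor}
\gamma=\gamma_{P,P_0}\circ(u_1\oplus u_2),
\end{equation}
where $P=(\xi_1,\xi_2)$ is a frame of $T$ and $u_i\in\Isom(L_i,L_{\xi_i})$. Indeed, $\xi_i$ must be the Gram matrix of the $L_i$-component of $\gamma^{-1}x$.

\emph{Step 1.} We prove (1). The function $\|\Phi(y)\|$ is bounded. So it suffices to bound, independently of $P$, the number of $\gamma$ lying over $P$ with $\gamma^{-1}x\in\cL^2$. The index in $\cL$ of a sublattice with Gram matrix $T$ is a fixed integer $N_0$. If $\gamma$ and $\gamma'$ are two such isometries, then $N_0\gamma'^{-1}\gamma$ therefore maps $\cL$ into itself. Now $\gamma'^{-1}\gamma$ acts on $L_1$ and $L_2$ by scalars $\epsilon_1,\epsilon_2$ with $\epsilon_i\bar\epsilon_i=1$. Hence $N_0\epsilon_i$ is an integer of $E$ all of whose conjugates have absolute value $N_0$. There are only finitely many such integers.

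\emph{Step 2.} We choose test vectors. For an integer $N\geq1$, let $B_N\subseteq\widehat W'^2$ be the closure of $x+N\cL'^2$, and put
\[\Phi'_N=\vol(B_N)^{-1}\mathbf 1_{B_N}\otimes c\in\cS_{W'}.\]
We let $N$ tend to infinity through factorials. The hypothesis on $\eta$ gives
\begin{equation}\label{eq:orth}
\bigl(\eta,\theta_{\mathbf M}(\Phi'_N)\bigr)=0.
\end{equation}
If $\eta$ is exact, this is Stokes' theorem on a finite cover of the compact manifold $S_\Gamma$.

Fix a finite place $v$. Let $\mathcal U\subseteq\Herm_2(E_v)$ be a lattice so small that every element of $T+\mathcal U$ is the Gram matrix of a basis of $W'_v$. For large $N$, property (M2) shows that $\Phi'_N$ is an eigenvector for the dual lattice of $\mathcal U$, with the non-trivial character $b\mapsto\psi_v(\tr(bT))$. This has two consequences. First, every $G(\A_f)$-invariant functional vanishes at $\Phi'_N$. Second, if $W_v$ is not isometric to $W'_v$, then this character does not occur in $\cS_W$, and so $(\theta_{\mathbf L}(\Phi),\theta_{\mathbf M}(\Phi'_N))=0$.

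If $W$ is not isometric to $W'$, the Hasse principle provides a finite place $v$ at which they differ, since their signatures agree. Combining \eqref{eq:orth} with Proposition \ref{prop:pairing}, we find for large $N$ that
\begin{equation}\label{eq:sumN}
\sum_{(\mathbf L,\Phi)}\ \sum_{\gamma\in\Isom(W,W')}\langle R(\gamma)\Phi,\Phi'_N\rangle=0.
\end{equation}

\emph{Step 3.} We pass to the limit in \eqref{eq:sumN}. For fixed $\gamma$ and large $N$, the summand equals $\langle(R(\gamma)\Phi)(x),c\rangle$. It remains to find a summable majorant which does not depend on $N$.

Choose a finite set $S$ of finite places outside of which (M3) holds, the lattices $\cL$ and $\cL'$ are self-dual, and the components of $\Phi$ and $c$ are standard. Assume that $N$ is divisible by all places in $S$. If $v\mid N$, the $v$-component of any $y\in B_N$ is a basis of $\cL'_v$. So the summand vanishes unless $\gamma^{-1}\cL'_v\subseteq\cL_v$ for all $v\mid N$.

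At the places in $S$, this condition confines $\gamma$ to a fixed compact set $C_S$ of local isometries, and the contribution of these places is bounded by (M1). Now let $v\notin S$. If $v\mid N$, the condition forces $\gamma\cL_v=\cL_v'$; the local factor then has absolute value $1$, as does $\langle\omega_v(\gamma)\Phi^\circ_{W,v},\Phi^\circ_{W',v}\rangle$. If $v\nmid N$, the $v$-component of $\Phi'_N$ is $\Phi^\circ_{W',v}$. Thus the summand is bounded by a constant times
\[|\kappa(\gamma)|\,\mathbf 1_{C_S}(\gamma)\prod_{v\notin S}\bigl|\langle\omega_v(\gamma)\Phi^\circ_{W,v},\Phi^\circ_{W',v}\rangle\bigr|.\]
By compactness, $\mathbf 1_{C_S}$ is dominated by a finite sum of absolute values of matrix coefficients at $S$. The majorant is therefore summable, by the first assertion of Proposition \ref{prop:pairing}.

\emph{Step 4.} Dominated convergence yields the absolutely convergent identity
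\[\sum_{(\mathbf L,\Phi)}\ \sum_{\gamma\in\Isom(W,W')}\bigl\langle(R(\gamma)\Phi)(x),c\bigr\rangle=0.\]
Take $\Phi=\varphi\otimes\varphi'$ and write $\gamma$ as in \eqref{eq:factor}. By \eqref{eq:R},
\[(R(\gamma)\Phi)(x)=J_P\bigl((u_{1*}\varphi)(x_{\xi_1})\otimes(u_{2*}\varphi')(x_{\xi_2})\bigr).\]
Summing first over $u_1$ and $u_2$ gives (2).
\end{proof}

\section{Irrational pencils}

\subsection{Forms of the same sign}
When the two forms have the same sign, the matrices $T$ which occur are definite at every real place. In this case a minimal $T$ has essentially one frame that contributes, and no restriction beyond $n\geq4$ is needed.

\begin{theorem}\label{thm:same}
If $\alpha,\beta\in\cA_s$ are linearly independent, then $\alpha\wedge\beta\neq0$.
\end{theorem}

\begin{proof}
Write $\alpha=\theta(\varphi)$ and $\beta=\theta(\varphi')$, with $\varphi,\varphi'$ of sign $s$. Put $a=a_\varphi$, $b=a_{\varphi'}$ and
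\[D(\xi_1,\xi_2)=a(\xi_1)\otimes b(\xi_2)-b(\xi_1)\otimes a(\xi_2).\]
Let $Q_\xi\subseteq\C^2$ be the space of vectors $\bigl(\lambda(a(\xi)),\lambda(b(\xi))\bigr)$, where $\lambda$ runs over the linear functionals on $\cH_\xi$. Then $D(\xi_1,\xi_2)\neq0$ if and only if some vector of $Q_{\xi_1}$ and some vector of $Q_{\xi_2}$ form a basis of $\C^2$. Call a pair $\{\xi_1,\xi_2\}$ \emph{good} if $D(\xi_1,\xi_2)\neq0$ and $[\xi_1,\xi_2]\neq0$.

We first show that good pairs exist. Form the bipartite graph in which the proportionality class of each $\xi$ is joined to every line of $\C^2$ contained in $Q_\xi$. By Lemma \ref{lem:expansion} applied to $\alpha$, at least two classes lie on edges. By the same lemma applied to the non-zero linear combinations of $\alpha$ and $\beta$, the spaces $Q_\xi$ span $\C^2$; so at least two lines lie on edges. A bipartite graph with no two disjoint edges is a star, apart from isolated vertices. Hence our graph has two disjoint edges, and they give a good pair.

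The supports of $a$ and $b$ lie in a lattice, so the numbers $|\Nm[\xi_1,\xi_2]|$ lie in a discrete set. Choose a good pair for which this number is minimal, and let $T=\xi_1+\xi_2$. This matrix is definite at every real place.

Suppose that $(\xi_1',\xi_2')$ is a frame of $T$ with $D(\xi_1',\xi_2')\neq0$ and $\{\xi_1',\xi_2'\}\neq\{\xi_1,\xi_2\}$. By Lemma \ref{lem:frames}, the associated element $t$ satisfies $0<\tau(t)<1$ for all $\tau$. Therefore
\[0<|\Nm[\xi_i,\xi_1']|<|\Nm[\xi_1,\xi_2]|\qquad(i=1,2).\]
Take a basis of $\C^2$ with one vector in $Q_{\xi_1}$ and one in $Q_{\xi_2}$. A non-zero vector of $Q_{\xi_1'}$ cannot be proportional to both. So one of the pairs $\{\xi_i,\xi_1'\}$ is good, which contradicts minimality.

Now suppose that $\alpha\wedge\beta=0$, and apply Proposition \ref{prop:product} with $P_0=(\xi_1,\xi_2)$. By \eqref{eq:J}, a frame $P$ and its reverse together contribute $J_P(D(P))$. We have just seen that only $P_0$ and its reverse can contribute. Hence $J_{P_0}(D(\xi_1,\xi_2))=0$. This is impossible, because $J_{P_0}$ is an isometry.
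\end{proof}

\subsection{A packing estimate}
For forms of different signs, infinitely many frames may contribute. The next lemma controls their sum, uniformly in $d$.

\begin{lemma}\label{lem:packing}
Assume that $m\geq13$, and let $T$ be indefinite at some real place. Let $\cP$ be a set of frames of $T$ such that, for any two distinct members, the element $t$ of Lemma \ref{lem:frames} satisfies $|\Nm(t(1-t))|\geq1$. Then for each $P_0\in\cP$ we have
\[\sum_{P\in\cP\smallsetminus\{P_0\}}H(P,P_0)^{-m/2}\leq\frac{19}{20}.\]
\end{lemma}

\begin{proof}
Let $I$ be as in \S\ref{sec:frames}, and put $e=\#I\geq1$. At a definite place we have $|\tau(t(1-t))|\leq1/4$. So for distinct $P,P'\in\cP$, Lemma \ref{lem:frames} gives
\begin{equation}\label{eq:sep}
\prod_{\tau\in I}h_\tau(h_\tau-1)\geq1,\qquad h_\tau=h(z_{P,\tau},z_{P',\tau}).
\end{equation}
Since $h^3-4h(h-1)=h(h-2)^2\geq0$, it follows that
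\begin{equation}\label{eq:far}
H(P,P')\geq4^{e/3}.
\end{equation}

Put $B(z)=\{w\in\D:h(z,w)<9/8\}$. If $B(z)$ meets $B(z')$, the triangle inequality gives $h(z,z')<(2\cdot\frac98-1)^2=\frac{25}{16}$, and then $h(z,z')(h(z,z')-1)<1$. By \eqref{eq:sep}, the polydiscs $\prod_{\tau\in I}B(z_{P,\tau})$ for $P\in\cP$ are thus pairwise disjoint.

Let $d\nu(w)=\frac2\pi(1-|w|^2)^{-2}\,dx\,dy$ be the invariant measure on $\D$, where $w=x+iy$. A direct computation at $z=0$ gives
\[\int_\D h(z,w)^{-3}\,d\nu(w)=1,\qquad\int_{B(z)}h(z,w)^{-3}\,d\nu(w)=1-\Bigl(\frac89\Bigr)^2=\frac{17}{81}.\]
Moreover, for all $z_0,z\in\D$,
\[\int_{B(z)}h(z_0,w)^{-3}\,d\nu(w)\geq\frac{17}{81}\,h(z_0,z)^{-3}.\]
To check this, move $z$ to $0$. Then $h(z_0,w)=h(z_0,0)\,h(0,w)\,|1-\bar z_0w|^2$, and the subharmonic function $|1-\bar z_0w|^{-6}$ has mean at least $1$ on every circle centred at $0$.

Taking the product over $\tau\in I$ and summing over the disjoint polydiscs, we obtain
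\[\sum_{P\in\cP}H(P,P_0)^{-3}\leq\Bigl(\frac{81}{17}\Bigr)^e.\]
Finally $m/2-3\geq7/2$. By \eqref{eq:far}, the sum in the statement is at most $\bigl(\frac{81}{17}\cdot4^{-7/6}\bigr)^e$, and $\frac{81}{17}\cdot4^{-7/6}<0.946$.
\end{proof}

\subsection{The genus of a pencil}
We can now prove \eqref{main} and \eqref{main2}.

\begin{theorem}\label{thm:main}
Let $n\geq4$, and let $\Gamma\subseteq G(F)$ be a neat congruence subgroup. Let $f\colon X_\Gamma\to C$ be a non-constant morphism to a smooth projective curve of genus $g$. Then $g\leq2^{d-1}$. If $n\geq12$, then $g\leq1$.
\end{theorem}

\begin{proof}
Let $U=f^*H^1(C,\Q)$. The space $U^{1,0}$ has dimension $g$, and the wedge product of any two of its elements is zero. By Theorem \ref{thm:same}, each $U^{1,0}\cap\cA_s$ has dimension at most one. Lemma \ref{lem:pure} then gives $g\leq2^{d-1}$.

Suppose now that $n\geq12$ and $g\geq2$. Then $d>1$, and there are non-zero forms
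\[\alpha=\theta(\varphi)\in U^{1,0}\cap\cA_s,\qquad\beta=\theta(\varphi')\in U^{1,0}\cap\cA_{s'},\]
where $\varphi,\varphi'$ have distinct signs $s,s'$, both positive at $\tau_1$. Since $H^2(C,\C)$ is one-dimensional, we can rescale $\beta$ so that
\begin{equation}\label{eq:relations}
\alpha\wedge\beta=0\qquad\text{and}\qquad\alpha\wedge\bar\alpha-\beta\wedge\bar\beta\ \text{ is exact on }S_\Gamma.
\end{equation}

Let $\Sigma=\supp a_\varphi\cup\supp a_{\varphi'}$. The union is disjoint because $s\neq s'$. The set $\Sigma$ lies in a lattice, and it contains non-proportional elements by Lemma \ref{lem:expansion}. Choose non-proportional $\xi,\xi'\in\Sigma$ for which
\[\Delta=|\Nm[\xi,\xi']|\]
is minimal. We distinguish two cases.
\begin{itemize}
\item If $\xi$ and $\xi'$ lie in different supports, put $T=\xi+\xi'$ and $\eta=\alpha\wedge\beta$. Then $s(T)=s+s'$.
\item If they lie in the same support, put $T=\xi-\xi'$ and $\eta=\alpha\wedge\bar\alpha-\beta\wedge\bar\beta$. Then $s(T)=0$.
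\end{itemize}
In both cases $|\Nm\det T|=\Delta$, the matrix $T$ is indefinite at some real place, and Proposition \ref{prop:product} applies to $\eta$ by \eqref{eq:relations}. Let $\cP$ be the set of frames $P$ of $T$ with $c_P\neq0$.

In the first case, $\cP$ consists of the frames lying in $\supp a_\varphi\times\supp a_{\varphi'}$. In the second case, it consists of the frames lying in one of the two disjoint sets
\[\supp a_\varphi\times(-\supp a_\varphi),\qquad\supp a_{\varphi'}\times(-\supp a_{\varphi'}).\]
In either case $\cP$ is not empty, and the entries of its members lie in $\Sigma\cup-\Sigma$. A comparison of signs shows that $\cP$ never contains both a frame and its reverse.

Let $P=(\xi_1,\xi_2)$ and $P'=(\xi_1',\xi_2')$ be distinct members of $\cP$. By Lemma \ref{lem:frames}, the elements $[\xi_1,\xi_2']=t\det T$ and $[\xi_1,\xi_1']=(1-t)\det T$ are non-zero. The minimality of $\Delta$ therefore implies
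\[|\Nm t|\geq1,\qquad|\Nm(1-t)|\geq1.\]
So $\cP$ satisfies the hypothesis of Lemma \ref{lem:packing}.

By Proposition \ref{prop:product}(1), the number $M=\sup_P\|c_P\|$ is finite, and it is positive. Choose $P_0\in\cP$ with $\|c_{P_0}\|>\frac{19}{20}M$. Apply Proposition \ref{prop:product}(2) to this frame, with $c=J_{P_0}(c_{P_0})$. Using \eqref{eq:J} and Lemma \ref{lem:packing}, we get
\[\|c_{P_0}\|^2\leq\sum_{P\in\cP\smallsetminus\{P_0\}}H(P,P_0)^{-m/2}\,\|c_P\|\,\|c_{P_0}\|\leq\frac{19}{20}\,M\,\|c_{P_0}\|.\]
This contradicts the choice of $P_0$.
\end{proof}

\subsection{Topological applications}\label{sec:appl}
We use the isotropic subspace theorem of Catanese \cite[Theorem 1.10]{Cat} in the following form. If $X$ is a compact K\"ahler manifold and the cup product vanishes on a subspace of $H^1(X,\C)$ of dimension $r\geq2$, then $X$ maps holomorphically onto a curve of genus at least $r$.

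\begin{corollary}\label{cor:cup}
Assume that $n\geq12$, or that $n\geq4$ and $F=\Q$. Let $\Gamma\subseteq G(F)$ be a neat congruence subgroup. Then $u\cup v\neq0$ for all linearly independent $u,v\in H^1(X_\Gamma,\C)$.
\end{corollary}

\begin{proof}
Combine Catanese's theorem for $r=2$ with Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:free}
Let $n\geq4$, and let $\Gamma\subseteq G(F)$ be any congruence subgroup. If $\Gamma$ maps onto a free group of rank $r$, then $r\leq2^{d-1}$. If $n\geq12$, then $r\leq1$.
\end{corollary}

\begin{proof}
We may assume that $r\geq2$. A subgroup of finite index in a free group of rank $r$ is free of rank at least $r$, so we may also assume that $\Gamma$ is neat.

We claim that the surjection factors through $\pi_1(X_\Gamma)$. If $d>1$ there is nothing to prove. If $d=1$, then $\pi_1(X_\Gamma)$ is the quotient of $\Gamma$ by the normal subgroup generated by the centres of the cusp stabilizers. Each stabilizer is a lattice in a Heisenberg group. Its image in a free group is nilpotent, hence cyclic, so its commutator subgroup maps trivially. This subgroup has finite index in the centre, and free groups are torsion-free. Hence the centre also maps trivially, which proves the claim.

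The first cohomology of the free group now pulls back to an $r$-dimensional subspace of $H^1(X_\Gamma,\C)$ on which the cup product vanishes. Catanese's theorem and Theorem \ref{thm:main} give the result.
\end{proof}

\begin{remark}
The bound $r\leq1$ in Corollary \ref{cor:free} is attained. By \cite{Kaz,Shi}, every sufficiently small congruence subgroup of $G(F)$ maps onto $\Z$.
\end{remark}

\end{document}
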